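\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand\eps{\varepsilon}
\newcommand\F{\mathbb{F}}
\newcommand\E{\mathbb{E}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\CE{\mathcal{E}}
\newcommand\CT{\mathcal{T}}
\newcommand\wh{\widehat}
\newcommand\tr{\operatorname{tr}}

\begin{document}
\title[An asymptotic sum-product formula]{An asymptotic sum-product formula above $p^{3/5}$ in prime fields and above $q^{2/3}$ in all finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

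\begin{abstract}
We find an asymptotic formula for the least value of $\max(|A+A|,|A\cdot A|)$ over sets $A\subset\F_p$ of size $N$, valid whenever $N/(p^{3/5}(\log p)^{6/5})\to\infty$. It extends Shao's theorem on dense sets, and it gives his conjectured lower bound $(1-o(1))(2pN)^{1/2}$ for $N=o(p)$ throughout this range. We also solve the problem, up to factors $1+o(1)$ in the two sizes, in every finite field $\F_q$ for $N\geq q^{2/3}(\log q)^4$. The proofs rest on showing that the small Fourier coefficients of a nearly extremal set carry little energy, both additively and multiplicatively.
\end{abstract}

\maketitle

\section{Introduction}

Let $\F_q$ be the field with $q$ elements. For $A\subset\F_q$ write $A+A$ and $A\cdot A$ for the sets of sums and of products of two elements of $A$. The sum-product problem asks for the size of
$$
f_q(N)=\min_{A\subset\F_q,\ |A|\geq N}\max(|A+A|,|A\cdot A|),\qquad 0<N\leq q-1.
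$$

For prime $q=p$, the first power gain over the trivial bound is due to Bourgain, Katz and Tao \cite{BKT}. Garaev \cite{Garaev} showed that $f_p(N)\asymp(pN)^{1/2}$ for $N>p^{2/3}$. Recently Lewko \cite{Lewko} and Miao and Xie \cite{MX} proved a Szemer\'edi--Trotter theorem in $\F_p^2$. Their applications include the bounds $f_p(N)\gg\min((pN)^{1/2},N^{5/4})$ in \cite{MX}, and $f_p(N)\gg_\eps N^{52/41-\eps}$ for $N\leq p^{41/71}$ in \cite{Lewko}. Neither bound reaches the order $(pN)^{1/2}$ when $N=o(p^{2/3})$.

The question of the best constant was taken up by Shao \cite{Shao}, who proved for fixed $\alpha\in(0,1)$ that
\begin{equation}\label{eq:shao}
\liminf_{p\to\infty}\frac{f_p(\alpha p)}{p}=\min\Big\{1,\ \min_{\ell\geq1}\max\Big(2\ell\alpha,\frac1\ell\Big)\Big\}.
\end{equation}
He conjectured that $f_p(N)\geq(1-o(1))(2pN)^{1/2}$ when $p^{1-c}\leq N=o(p)$, for some small $c>0$. He also observed that \eqref{eq:shao} fails in characteristic $2$. Our first result is an asymptotic formula for every large prime, in a range that extends well below Garaev's.

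\begin{theorem}\label{thm:prime}
Let $p\to\infty$ through the primes, and let $N=\alpha p\leq p-1$ satisfy $N/(p^{3/5}(\log p)^{6/5})\to\infty$. Then
$$
f_p(N)=(1+o(1))\,p\cdot\min\Big\{1,\ \min_{\ell\mid p-1}\ \min_{j\geq1}\ \max\Big(\frac{2\ell\alpha}{j},\frac{2j-1}{\ell}\Big)\Big\},
$$
where $\ell$ and $j$ are positive integers.
\end{theorem}

The two entries of the maximum have product $2\alpha(2-1/j)\geq2\alpha$. Hence Shao's conjecture holds for every $c<2/5$. More precisely, for $\alpha\to0$ the ratio $f_p(N)/(pN)^{1/2}$ lies between $\sqrt2-o(1)$ and $2+o(1)$, and it tends to $\sqrt2$ exactly when $p-1$ has a divisor $\ell\sim(2\alpha)^{-1/2}$. For fixed $\alpha$ we recover \eqref{eq:shao}: every $\ell$ divides $p-1$ for infinitely many $p$, and for $j\leq\ell$ the maximum does not increase when $(\ell,j)$ is replaced by $(\lfloor\ell/j\rfloor,1)$.

In a general finite field, additive subgroups also play a part. For a positive integer $n$ and real $T\geq1$, put
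$$
m_n(T)=\max\{jd:\ d\mid n,\ j\geq1,\ jd\leq n,\ (2j-1)d\leq T\}.
$$
This is the largest size of a set with at most $T$ sums in an abelian group of order $n$; see \cite{EKP}. Define
$$
\Phi_q(N)=\min\{T\geq1:\ m_q(T)\,m_{q-1}(T)\geq qN\}.
$$
This is an integer not exceeding $q$. The bound $m_n(T)\leq T$ and the choice $d=1$ give
\begin{equation}\label{eq:Phi-size}
(qN)^{1/2}\leq\Phi_q(N)\leq2(qN)^{1/2}+1.
\end{equation}

\begin{theorem}\label{thm:general}
Let $\eps\in(0,1/2)$, let $q$ be a prime power that is large enough in terms of $\eps$, and let $q^{2/3}(\log q)^4\leq N\leq q-1$. Then
\begin{equation}\label{eq:sandwich}
(1-\eps)\,\Phi_q((1-\eps)N)\leq f_q(N)\leq\Phi_q(N).
\end{equation}
\end{theorem}

The factor $1-\eps$ inside $\Phi_q$ allows for the jumps that this function has in small characteristic. For dense sets we obtain the following counterpart of \eqref{eq:shao}.

\begin{corollary}\label{cor:char}
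Fix a prime $p$ and $\alpha\in(0,1)$. Then
$$
\liminf_{k\to\infty}\frac{f_{p^k}(\alpha(p^k-1))}{p^k}=g_p(\alpha):=\inf\max\Big(\frac{2i-1}{p^t},\frac{2j-1}{\ell}\Big),
$$
the infimum being over integers $t\geq0$ and $i,j,\ell\geq1$ with $p\nmid\ell$ and $ij\geq\alpha p^t\ell$.
\end{corollary}

For instance $g_2(1/6)=1/2$, so the example in characteristic $2$ given in \cite{Shao} is optimal.

\begin{example}\label{ex:upper}
We show that $f_q(N)\leq\Phi_q(N)$ for all $q$ and $N$. Let $G$ be a cyclic or elementary abelian group of order $n$, and let $H$ be a subgroup of order $d$. Label $G/H$ by $0,1,\dots,n/d-1$, using residues in the cyclic case and reading coordinates as digits in the elementary case. The label of a sum is at most the sum of the labels. So the union of the first $j$ cosets has $jd$ elements and at most $(2j-1)d$ sums.

With $T=\Phi_q(N)$, this gives $X\subset\F_q$ and $Y\subset\F_q^\times$ such that $|X+X|\leq T$, $|Y\cdot Y|\leq T$ and $|X||Y|\geq qN$. The mean of $|(X+x)\cap Y|$ over $x\in\F_q$ is $|X||Y|/q$, so one of the sets $(X+x)\cap Y$ has the required properties.
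\end{example}

\begin{remark}
One would like \eqref{eq:sandwich} for all $N\geq q^{1/2+\eps}$; subfields show that it can fail at $N=q^{1/2}$. We neither prove nor disprove this. In prime fields the exponent $3/5$ is the limit of both the additive and the multiplicative half of our argument.
\end{remark}

The overall plan comes from \cite{Shao}: enclose most of $A$ in an additively structured object and in a multiplicatively structured one, bound their sizes by Kneser's theorem, and show by Gauss sums that the two are independent. Semchankau's wrappers \cite{Semchankau} are an earlier device of this kind, and Soe and Souza \cite{SoeSouza} have used them for dense solution-free sets in all finite fields. Our task is to construct the structured objects when $A$ is sparse and its doubling constants are powers of $q$.

\section{Proof outline of Theorems \ref{thm:prime} and \ref{thm:general}}\label{sec:outline}

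Both lower bounds follow from one statement.

\begin{theorem}\label{thm:main}
Consider a sequence of sets $A\subset\F_q^\times$ with $q\to\infty$. Put $N=|A|$ and $K=(q/N)^{1/2}$, and suppose that
$$
T:=\max(|A+A|,|A\cdot A|)\leq3KN.
$$
Assume one of the following:
\begin{itemize}
\item[(P)] $q=p$ is prime and $K^3(\log p)^3=o(N)$;
\item[(Q)] $q^2/N^3\ll(\log q)^{-12}$.
\end{itemize}
Then for fixed $\eps\in(0,1/2)$ and all large $q$,
$$
m_q(T+\eps KN)\,m_{q-1}(T+\eps KN)\geq(1-\eps)qN.
$$
\end{theorem}

\begin{proof}[Proof of Theorems \ref{thm:prime} and \ref{thm:general} assuming Theorem \ref{thm:main}]
Take any sequence of pairs $(q,N_0)$, with $q\to\infty$, in the range of either theorem. From a set attaining $f_q(N_0)$, choose a subset $A\subset\F_q^\times$ of size $N=\lceil N_0\rceil-1$. By Example \ref{ex:upper} and \eqref{eq:Phi-size}, we have $T\leq f_q(N_0)\leq3KN$ for large $q$. Also (P) or (Q) holds. Theorem \ref{thm:main}, with $\eps/2$ for $\eps$, gives
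$$
\Phi_q((1-\eps)N_0)\leq f_q(N_0)+\tfrac{\eps}{2}(qN_0)^{1/2}\leq f_q(N_0)+\eps\,\Phi_q((1-\eps)N_0).
$$
Thus \eqref{eq:sandwich} holds in both ranges, which proves Theorem \ref{thm:general}.

For Theorem \ref{thm:prime}, note that $m_p(T)=\lceil T/2\rceil$ for integers $1\leq T<p$. Hence $\Phi_p(N)$ differs by at most $1$ from
$$
\Psi_p(N)=\min\Big\{p,\ \min_{d\mid p-1}\min_{j\geq1}\max\Big(\frac{2pN}{jd},(2j-1)d\Big)\Big\}.
$$
Since $\Psi_p((1-\eps)N)\geq(1-\eps)\Psi_p(N)$, we get $f_p(N)\sim\Psi_p(N)$. Now write $d=(p-1)/\ell$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:char}]
We have $g_p\leq1$, so only tuples with $i\leq p^t$ and $j\leq\ell$ matter. Each $\ell$ coprime to $p$ divides $p^k-1$ for infinitely many $k$, so Example \ref{ex:upper} gives the upper bound. From the definitions, $\Phi_q(\beta(q-1))\geq(q-1)g_p(\beta)$ for $q=p^k$. By Theorem \ref{thm:general}, it therefore suffices to show that $g_p(\alpha)\leq\lim_{\beta\uparrow\alpha}g_p(\beta)$.

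Take a sequence $\beta\uparrow\alpha$ and tuples admissible for $\beta$ whose values tend to this limit. A tuple that occurs infinitely often is admissible for $\alpha$. If there is no such tuple, then $\max(i,j)\to\infty$. Multiplying the larger of $i,j$ by $\alpha/\beta$ and rounding up then makes the tuple admissible for $\alpha$, and changes its value by a factor $1+o(1)$.
\end{proof}

\subsection{Regular sets}

From now on we work under the hypotheses of Theorem \ref{thm:main}, with $q$ large. Let $G$ denote either $\F_q$ or $\F_q^\times$, written additively when both are treated at once. Put $n=|G|$, and let $S$ be the sumset of $A$ in $G$. Thus
$$
\tfrac12K^2N\leq n\leq K^2N,\qquad |S|\leq3KN.
$$
Norms and inner products use counting measure on $G$ and probability measure on the group of characters. We write
$$
\wh f(\gamma)=\sum_xf(x)\overline{\gamma(x)},\qquad (f\circ g)(x)=\sum_yf(x+y)g(y),
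$$
and $f*g$ for the usual convolution. The Wiener norm $\|\wh f\|_1$ is submultiplicative and is at least $\|f\|_\infty$. Also $\|\wh{f\circ g}\|_1\leq\|f\|_2\|g\|_2$.

For $B\subset G$ let $r_B=1_B\circ1_B$ and $E_k(B)=\sum_xr_B(x)^k$. Then $E_2(B)=\|\wh{1_B}\|_4^4$, and $\|\wh h\|_4^4\leq E_2(B)$ whenever $|h|\leq1_B$. For $B\subset A$ and $\eta\in(0,1]$, the energy carried by the small Fourier coefficients is
$$
\CE_\eta(B)=\E_\gamma|\wh{1_B}(\gamma)|^4\,1_{|\wh{1_B}(\gamma)|\leq\eta N}.
$$
In particular $\CE_1(B)=E_2(B)$.

\begin{definition}
A set $B\subset A$ (more exactly, a sequence of such sets) is \emph{regular} in $G$ if there is a constant $C$ such that, for each fixed $\eta\in(0,1]$ and all large $q$,
$$
\CE_\eta(B)\leq C\eta^{2/3}N^3/K.
$$
\end{definition}

Implied constants may depend on $C$ and on a fixed parameter $\eps$. They do not depend on $q$, nor on $\eta$ unless this is indicated. If $E_2(B)\ll N^3/K$, as holds for regular sets, then
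\begin{equation}\label{eq:large}
\E_\gamma|\wh{1_B}(\gamma)|^2\,1_{|\wh{1_B}(\gamma)|>\eta N}\leq\frac{E_2(B)}{\eta^2N^2}\ll\frac{N}{\eta^2K}.
\end{equation}

\begin{proposition}[Regularity]\label{prop:regular}
For fixed $\eps\in(0,1/2)$ there is a set $B\subset A$, with $|A\setminus B|\leq\eps N$, that is regular in both $\F_q$ and $\F_q^\times$.
\end{proposition}

\subsection{Majorants}

We use functions, rather than sets, as our structured objects.

\begin{definition}
An \emph{$M$-majorant} of $B\subset A$ in $G$ is a function $F:G\to\R$ with
$$
F\geq1_B,\qquad\|F\|_1\leq MKN,\qquad\|\wh F\|_1^2\leq M.
$$
\end{definition}

Most of a regular set has a majorant whose mass is as small as Kneser's theorem suggests.

\begin{proposition}[Majorant of optimal mass]\label{prop:sharp}
Let $B\subset A$ be regular in $G$, with $|B|\geq N/2$, and fix $\eps\in(0,1/2)$. Then there is a function $F\geq0$ on $G$ such that $F\geq1$ at all but at most $\eps N$ points of $B$, and
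$$
\|\wh F\|_1\ll1,\qquad\|F\|_1\leq m_n(|S|+\eps KN)+3\eps KN.
$$
\end{proposition}

Section \ref{sec:tools} collects the tools needed for Proposition \ref{prop:regular}. Case (Q) is proved in Section \ref{sec:general}, by an iteration in which a majorant in one group yields a better majorant in the other. Case (P) is proved in Section \ref{sec:prime}. There, additive regularity comes from applying the Szemer\'edi--Trotter theorem to the large spectrum, and multiplicative regularity comes from a comparison of traces. Proposition \ref{prop:sharp} is proved in Section \ref{sec:sharp}, and Theorem \ref{thm:main} in Section \ref{sec:deduction}.

\section{Majorants and the large spectrum}\label{sec:tools}

A function on one of our two groups is viewed as a function on the other by restriction, or by giving it the value $0$ at $0$. Its Wiener norm always refers to the original group.

\begin{lemma}\label{lem:gauss}
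If $F$ is a function on one of the two groups, then its Fourier coefficient at any nontrivial character of the other has modulus at most $q^{1/2}\|\wh F\|_1$. Moreover, for $F:\F_q\to\R_{\geq0}$ and $H:\F_q^\times\to\R_{\geq0}$,
$$
\Big|\sum_{x\neq0}F(x)H(x)-\frac{\|F\|_1\|H\|_1}{q}\Big|\leq q^{1/2}\|\wh F\|_1\|\wh H\|_1.
$$
\end{lemma}

\begin{proof}
For an additive character $\psi$ and a multiplicative character $\chi$, not both trivial, we have $|\sum_{x\neq0}\psi(x)\chi(x)|\leq q^{1/2}$. The first claim follows by Fourier inversion. For the second, expand $F$ in additive characters and apply the first claim to $H$.
\end{proof}

The next lemma constructs majorants by least squares.

\begin{lemma}\label{lem:majorant}
Let $B\subset A$ with $|B|\geq N/2$, and let $\eps\in(0,1/2)$. Among the probability measures $\mu$ on $B$ with $\|\mu\|_\infty\leq1/(\eps N)$, choose one that minimizes $\|1_S\circ\mu\|_2$. Put
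$$
u=1_S\circ\mu,\qquad\lambda=\|u\|_2^2,\qquad F=\lambda^{-1}\,1_S\circ u.
$$
Then $F$ is a $(9KN/\lambda)$-majorant of a set $B'\subset B$ with $|B\setminus B'|\leq\eps N$. Furthermore:
\begin{itemize}
\item[(i)] If $B$ is regular in $G$ and $\eps$ is fixed, then $\lambda\gg KN$.
\item[(ii)] If $L,M>0$ satisfy
$$
E_3(B)\leq\frac{MN^4}{K^2}\quad\text{and}\quad\sum_{x:\ r_B(x)>LN/K}r_B(x)^2\leq\frac{\eps^4N^3}{96K},
$$
then $\lambda\geq c\,\eps^{10}KN/(LM)$, where $c>0$ is absolute.
\end{itemize}
\end{lemma}

\begin{proof}
The admissible measures form a nonempty compact convex set. By minimality, every admissible $\mu'$ satisfies
$$
\langle F,\mu'\rangle=\lambda^{-1}\langle u,1_S\circ\mu'\rangle\geq1.
$$
If $F<1$ at $\eps N$ or more points of $B$, the uniform measure on those points would violate this. Also $F\geq0$, $\|F\|_1=|S|^2/\lambda$ and $\|\wh F\|_1^2\leq|S|/\lambda$. This proves the first claim.

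(i) Since $u=1$ on $A$, we have $\langle\wh u,\wh{1_B}\rangle=|B|\geq N/2$. By H\"older's inequality, the characters with $|\wh{1_B}|\leq\eta N$ contribute at most
$$
\|\wh{1_S}\|_2\|\wh\mu\|_4\,\CE_\eta(B)^{1/4}\leq\frac{|S|^{1/2}E_2(B)^{1/4}\CE_\eta(B)^{1/4}}{\eps N}\ll\eta^{1/6}N.
$$
Fix $\eta$ so that this is at most $N/4$. By \eqref{eq:large}, the other characters contribute $O(\lambda^{1/2}\eta^{-1}(N/K)^{1/2})$. Hence $\lambda\gg KN$.

(ii) The set $D=\{\mu\geq1/(2N)\}$ has $\mu$-measure at least $1/2$, so $|D|\geq\eps N/2$. Moreover
\begin{equation}\label{eq:lambda}
4N^2\lambda\geq\|1_S\circ1_D\|_2^2=\sum_xr_D(x)r_S(x).
\end{equation}
We use Li's form \cite{Li} of an inequality of Schoen and Shkredov \cite{SS}:
\begin{equation}\label{eq:Li}
|D|^2E_{3/2}(D)^2\leq E_3(D)\sum_xr_D(x)r_S(x).
\end{equation}
To recall the proof, let $D_x=D\cap(D-x)$ and $e(x)=\sum_yr_{D_x}(y)r_D(y)$, so that $\sum_xe(x)=E_3(D)$. As $D_x+D\subset S\cap(S-x)$, the Cauchy--Schwarz inequality gives $|D|r_D(x)\leq(r_S(x)e(x))^{1/2}$. Multiply by $r_D(x)^{1/2}$, sum over $x$, and apply Cauchy--Schwarz again.

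Now $E_2(D)\geq|D|^4/|S|\geq\eps^4N^3/(48K)$. By hypothesis, at least half of $E_2(D)$ comes from $x$ with $r_D(x)\leq LN/K$. Therefore
$$
E_{3/2}(D)\geq\Big(\frac{K}{LN}\Big)^{1/2}\frac{\eps^4N^3}{96K}.
$$
Insert this and $E_3(D)\leq MN^4/K^2$ into \eqref{eq:Li}, and use \eqref{eq:lambda}.
\end{proof}

We also record the first steps of the Tomas--Stein argument. For $B\subset A$ and $t>0$ let $R_t=\{\gamma:|\wh{1_B}(\gamma)|>tN\}$. Choose $a_\gamma$ of modulus $1$ so that $f=\sum_{\gamma\in R_t}a_\gamma\gamma$ satisfies $\sum_{x\in B}f(x)\geq tN|R_t|$. By Cauchy--Schwarz,
\begin{equation}\label{eq:TS}
t^2N|R_t|^2\leq\sum_x|f(x)|^2F(x)\qquad\text{whenever }F\geq1_B.
\end{equation}
For $t_0>0$, we bound the contribution to $\CE_\eta(B)$ of the characters with $|\wh{1_B}|\leq2t_0N$ by Parseval's identity, and split the others dyadically. This gives
\begin{equation}\label{eq:dyadic}
\CE_\eta(B)\ll t_0^2N^3+\frac{N^3}{K^2}\sum_{\substack{t\in\{\eta/2,\eta/4,\dots\}\\ t>t_0}}t^4|R_t|.
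\end{equation}

\section{Regularity in general finite fields}\label{sec:general}

In this section we assume (Q), and we put
$$
\xi=q^2/N^3=K^2q/N^2\ll(\log q)^{-12}.
$$

\begin{lemma}\label{lem:E3}
Let $B\subset A$. In either group $G$,
\begin{equation}\label{eq:tail}
\sum_{x:\ r_B(x)>12N/K}r_B(x)^2\leq12\xi N^3/K.
\end{equation}
If $B$ has an $M$-majorant in the other group, then $E_3(B)\leq(144+52\xi M)N^4/K^2$ in $G$.
\end{lemma}

\begin{proof}
Let $F\geq1_B$ be a function on the other group with $\|F\|_1\leq M'KN$. In $G$ we have $r_B\leq F\circ1_B$. The mean of $F\circ1_B$ is at most $N\|F\|_1/n\leq2M'N/K$. By Parseval's identity and Lemma \ref{lem:gauss}, the sum of its squared deviations from the mean is at most $qN\|\wh F\|_1^2$. Hence
\begin{equation}\label{eq:variance}
\sum_{x:\ r_B(x)>4M'N/K}r_B(x)^2\leq4qN\|\wh F\|_1^2.
\end{equation}
The function $N^{-1}1_S\circ1_A$, formed in the other group, equals $1$ on $A$. Its mass is at most $3KN$ and its squared Wiener norm is at most $3K$. Taking it for $F$ gives \eqref{eq:tail}.

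For the second claim, split $E_3(B)$ according to the size of $r_B$. The values at most $12N/K$ contribute at most $144N^4/K^2$. By \eqref{eq:tail}, those in $(12N/K,4MN/K]$ contribute at most $48\xi MN^4/K^2$. By \eqref{eq:variance} for the $M$-majorant, the rest contribute at most $4MqN^2=4\xi MN^4/K^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:regular} in case \textup{(Q)}]
Put
$$
J=\lceil\log_2(3K)\rceil,\qquad\eps_j=\eps j^{-11/10}/22,\qquad M_j=C_12^j,
$$
where $C_1\geq1$ will depend only on $\eps$. Note that $2\sum_{j\geq1}\eps_j\leq\eps$. We construct sets $A=B_J\supset\dots\supset B_1$ such that $|B_{j+1}\setminus B_j|\leq2\eps_jN$ and $B_j$ has an $M_j$-majorant in each group. For $j=J$ we may use the majorants $N^{-1}1_S\circ1_A$.

Suppose that $B_{j+1}$ is given. Since $J\ll\log q$, for large $q$ we have $12\xi\leq\eps_j^4/96$ for all $j\leq J$. By Lemma \ref{lem:E3}, we may apply Lemma \ref{lem:majorant}(ii) to $B_{j+1}$ in each group, with parameters $\eps_j$ and $L=12$. Let $B_j$ be the intersection of the two resulting subsets. In each group it has an $M$-majorant with
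$$
M=C_2j^{11}(1+\xi M_{j+1}),
$$
where $C_2$ depends only on $\eps$. Choose $C_1$ so that $C_2j^{11}\leq M_j/2$ for all $j\geq1$. For large $q$ we also have $C_2J^{11}\xi\leq1/4$. Then $M\leq M_j$, which completes the construction.

Let $B=B_1$, fix $G$, and let $F$ be a $2C_1$-majorant of $B$ in the other group. Expanding the square in \eqref{eq:TS} and using Lemma \ref{lem:gauss}, we get
$$
t^2N|R_t|^2\ll KN|R_t|+q^{1/2}|R_t|^2.
$$
So $|R_t|\ll K/t^2$ for $t>t_0$, where $t_0^2$ is a large constant multiple of $q^{1/2}/N$. By \eqref{eq:dyadic},
$$
\CE_\eta(B)\ll q^{1/2}N^2+\eta^2N^3/K=(\xi^{1/2}+\eta^2)N^3/K.
$$
Thus $B$ is regular in $G$.
\end{proof}

\section{Regularity in prime fields}\label{sec:prime}

In this section we assume (P).

\subsection{Two incidence estimates}

We use the following result from \cite[Theorem 1]{Lewko}; see also \cite{MX}.

\begin{theorem}[Lewko]\label{thm:ST}
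The number of incidences between $k$ points and $l$ lines in $\F_p^2$ is at most $3(kl)^{2/3}+k+l+kl/p$.
\end{theorem}

For $\phi:\F_p^2\to\C$ and a line $\ell$, write $\phi(\ell)=\sum_{z\in\ell}\phi(z)$ and $c_\phi=p^{-1}\sum_z\phi(z)$. Each point lies on $p+1$ lines and each pair of distinct points lies on one, so
\begin{equation}\label{eq:Vinh}
\sum_\ell|\phi(\ell)-c_\phi|^2=p\|\phi\|_2^2-p|c_\phi|^2\leq p\|\phi\|_2^2.
\end{equation}
This is the estimate behind Vinh's incidence bound \cite{Vinh}.

The first lemma bounds double character sums by counting collinear triples. See \cite{ShSh} for an earlier use of this connection, and \cite{ER} for the count over the reals.

\begin{lemma}\label{lem:fourth}
Let $R\subset\F_p$, and let $|a_r|\leq1$ for $r\in R$. Let $\chi$ range over the multiplicative characters, with $\chi(0)=0$ and $\chi_0$ the trivial character. Then
$$
\E_\chi1_{\chi\neq\chi_0}\Big|\sum_{r,s\in R}a_r\overline{a_s}\chi(r-s)\Big|^4\ll|R|^6\log p.
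$$
\end{lemma}

\begin{proof}
Put $k=|R|$ and $b_r(\chi)=\sum_{s\in R}\overline{a_s}\chi(r-s)$. By Cauchy--Schwarz, the fourth power above is at most $k^2\sum_{r,r'\in R}|b_r(\chi)b_{r'}(\chi)|^2$. Let $\phi(s,s')=a_s\overline{a_{s'}}$ on $R^2$, and let $\phi=0$ elsewhere. If $\ell_{z,v}$ is the line of slope $v$ through $z=(r,r')$, then
$$
\overline{b_r(\chi)}\,b_{r'}(\chi)=\sum_{v\neq0}\chi(v)\big(\phi(\ell_{z,v})-\phi(z)\big).
$$
For $\chi\neq\chi_0$ we may replace $\phi(z)$ here by any constant $c_z$. By Parseval's identity it therefore suffices to find constants $c_z$ with
$$
\Sigma:=\sum_{z\in R^2}\sum_{\ell\ni z}|\phi(\ell)-c_z|^2\ll k^4\log p.
$$

Let $i(\ell)=|\ell\cap R^2|\leq k$ and $h_0=4\max(1,k^2/p)$. For $h_0\leq h\leq k$, Theorem \ref{thm:ST} shows that the number of lines with $i(\ell)\geq h$ is $O(k^4/h^3+k^2/h)=O(k^4/h^3)$. Hence
\begin{equation}\label{eq:rich}
\sum_{\ell:\ i(\ell)\geq h_0}i(\ell)^3\ll k^4\log p.
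\end{equation}

If $k^2\leq p$, take $c_z=\phi(z)$, so that $\Sigma\leq\sum_\ell i(\ell)(i(\ell)-1)^2$. The lines with $i(\ell)<4$ contribute $O(k^4)$, because $\sum_\ell i(\ell)(i(\ell)-1)\leq k^4$. The others are covered by \eqref{eq:rich}.

If $k^2>p$, take $c_z=c_\phi$, so that $\Sigma=\sum_\ell i(\ell)|\phi(\ell)-c_\phi|^2$. By \eqref{eq:Vinh}, the lines with $i(\ell)<h_0$ contribute at most $4k^4$. The other lines satisfy $|\phi(\ell)-c_\phi|\leq2i(\ell)$, and \eqref{eq:rich} applies again.
\end{proof}

For a function $g$ put $\|g\|_*=\int_0^\infty|\{|g|>t\}|^{2/3}\,dt$. If $g$ is defined on $\F_p$ and $g_1\geq g_2\geq\cdots$ are the values of $|g|$, then by H\"older's inequality
\begin{equation}\label{eq:lorentz}
\|g\|_*\leq\sum_jg_j\,j^{-1/3}\ll(\log p)^{1/3}\|g\|_{3/2}.
\end{equation}

\begin{lemma}\label{lem:four}
For $h_1,h_2:\F_p\to\C$ and $h_3,h_4:\F_p^\times\to\C$,
$$
\Big|\sum_{x_1-x_2=x_3x_4}\ \prod_{i=1}^4h_i(x_i)-\frac1p\prod_{i=1}^4\sum_xh_i(x)\Big|\ll\prod_{i=1}^4\|h_i\|_*.
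$$
\end{lemma}

\begin{proof}
Split each $h_i$ into four nonnegative parts, and write each part as an integral of indicators of its level sets. This reduces us to the case $h_i=1_{U_i}$. Let $\Pi=\prod_i|U_i|$. The number $I$ of solutions is the number of incidences between the points of $U_4\times U_1$ and the lines $y=x_3x+x_2$ with $x_3\in U_3$, $x_2\in U_2$. We must show that $|I-\Pi/p|\ll\Pi^{2/3}$.

If $\Pi\geq p^3$, then \eqref{eq:Vinh} and Cauchy--Schwarz give $|I-\Pi/p|\leq(p\Pi)^{1/2}\leq\Pi^{2/3}$. If $\Pi<p^3$, then $\Pi/p\leq\Pi^{2/3}$, and it is enough to show that $I\ll\Pi^{2/3}$. This is clear if some $|U_i|\geq\Pi^{1/3}$, since any three of the variables determine the fourth. Otherwise there are at most $\Pi^{2/3}$ points and at most $\Pi^{2/3}$ lines, and Theorem \ref{thm:ST} applies.
\end{proof}

\subsection{The additive group}

\begin{lemma}\label{lem:additive}
Every $B\subset A$ is regular in the additive group $\F_p$.
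\end{lemma}

\begin{proof}
We first construct a weight on the multiplicative group. Let $\mu$ be a probability measure on $A$ that minimizes $E=\|\mu*\mu\|_2^2=\|\wh\mu\|_4^4$. By Cauchy--Schwarz, $E\geq1/|A\cdot A|\geq1/(3KN)$. Perturbing $\mu$ towards the point mass at $a\in A$ shows that $((\mu*\mu)\circ\mu)(a)\geq E$. Hence $w=E^{-1}(\mu*\mu)\circ\mu$ satisfies
$$
w\geq1_A,\qquad\|w\|_1=E^{-1}\leq3KN,\qquad\|\wh w\|_{4/3}=E^{-1/4}\leq(3KN)^{1/4}.
$$

Now apply \eqref{eq:TS} in the additive group with $F=w$. Identify $R_t$ with a subset of $\F_p$, so that $f(x)=\sum_{r\in R_t}a_re^{2\pi irx/p}$. For $\chi\neq\chi_0$, the evaluation of Gauss sums gives
$$
\Big|\sum_{x\neq0}|f(x)|^2\overline{\chi(x)}\Big|=p^{1/2}\Big|\sum_{r,s\in R_t}a_r\overline{a_s}\chi(r-s)\Big|.
$$
For $\chi=\chi_0$ the sum on the left is at most $p|R_t|$. We expand $\sum_{x\neq0}|f(x)|^2w(x)$ in multiplicative characters, and use H\"older's inequality and Lemma \ref{lem:fourth} for the nontrivial ones. This gives
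$$
t^2N|R_t|^2\ll KN|R_t|+p^{1/2}|R_t|^{3/2}(KN\log p)^{1/4}.
$$
Therefore $t^4|R_t|\ll t^2K+pN^{-2}(KN\log p)^{1/2}$. Taking $t_0=1/p$ in \eqref{eq:dyadic}, we obtain
$$
\CE_\eta(B)\ll\eta^2N^3/K+K^{1/2}N^{5/2}(\log p)^{3/2}.
$$
By (P), the last term is $o(N^3/K)$.
\end{proof}

\subsection{The multiplicative group}

The proof just given is not symmetric in the two operations. For the multiplicative group we majorize $B$ by the product of an additive and a multiplicative majorant. We then show that the additive factor can be replaced by its mean in a certain trace. Bounding an energy by the trace of a cube is an idea from Shkredov's eigenvalue method \cite{Shkredov}.

\begin{proof}[Proof of Proposition \ref{prop:regular} in case \textup{(P)}]
By Lemma \ref{lem:additive}, only multiplicative regularity remains. Put $V=(N^4/K^2)^{1/3}$.

\smallskip
\emph{Step 1: an additive majorant.} Apply Lemma \ref{lem:majorant}(i) to $A$ in the additive group, with parameter $\eps/2$. We obtain $B_1\subset A$ with $|A\setminus B_1|\leq\eps N/2$, and an $O(1)$-majorant of $B_1$ of the form
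$$
F(x)=\lambda^{-1}\sum_{x_1-x_2=x}1_{A+A}(x_1)u(x_2).
$$
Here $\lambda\gg KN$, $0\leq u\leq1$ and $\|u\|_1\leq3KN$. Thus $\|u\|_*\leq\int_0^1(3KN/t)^{2/3}dt\ll(KN)^{2/3}$. Let $\sigma=\|F\|_1/p\ll1/K$. By Lemma \ref{lem:four} and \eqref{eq:lorentz}, for all $g,h:\F_p^\times\to\C$,
$$
\Big|\sum_{x,y\neq0}g(x)h(y)(F(xy)-\sigma)\Big|\ll(KN)^{1/3}(\log p)^{2/3}\|g\|_{3/2}\|h\|_{3/2}.
$$

For the rest of the proof we work in $\F_p^\times$, so that $(f\circ h)(x)=\sum_yf(xy)h(y)$. By (P) we have $KN^3(\log p)^2=o(V^3)$. By duality it follows that
\begin{equation}\label{eq:mixing}
\|(F-\sigma)\circ h\|_3=o(V)\qquad\text{uniformly for }\|h\|_{3/2}\ll N^{2/3}.
\end{equation}

\smallskip
\emph{Step 2: a multiplicative majorant.} We have $r_{B_1}\leq\sigma N+(F-\sigma)\circ1_{B_1}$. Treating separately the values of $r_{B_1}$ that exceed $2\sigma N$, we get
$$
E_3(B_1)\leq4\sigma^2N^4+8\|(F-\sigma)\circ1_{B_1}\|_3^3\leq MV^3
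$$
for some $M=O(1)$. Consequently the sum of $r_{B_1}^2$ over $\{r_{B_1}>LN/K\}$ is at most $(M/L)N^3/K$. So Lemma \ref{lem:majorant}(ii) applies with parameter $\eps/2$ and a large constant $L$. It gives $B\subset B_1$ with $|A\setminus B|\leq\eps N$, and a multiplicative $O(1)$-majorant $H$ of $B$. Note that $E_2(B)\leq(N^2E_3(B))^{1/2}\ll N^3/K$.

\smallskip
\emph{Step 3: triple correlations.} Put $\nu=FH$ and $\nu_0=\sigma H$. Then $\nu\geq1_B$, $\|\nu\|_\infty\ll1$ and $\|\nu_0\|_\infty\ll1/K$. Also $\|\nu_0\|_1\ll N$, and $\|\nu\|_1\ll N$ by Lemma \ref{lem:gauss}. Hence both functions have $\ell^{3/2}$ norm $O(N^{2/3})$.

Expand $H$ in characters and use the identity $((F-\sigma)\chi)\circ h=\chi\cdot((F-\sigma)\circ(\chi h))$. Since $\|\wh H\|_1\ll1$, we deduce from \eqref{eq:mixing} that
$$
\|(\nu-\nu_0)\circ h\|_3=o(V)\qquad\text{for }h\in\{\nu,\nu_0\}.
$$
As $\|\nu\circ\nu_0\|_3=\|\nu_0\circ\nu\|_3$, the $\ell^3$ norms of $\nu\circ\nu$, $\nu\circ\nu_0$ and $\nu_0\circ\nu_0$ differ by $o(V)$. They are all $O(V)$, because $\|\nu_0\circ\nu_0\|_3^3\leq\|\nu_0\|_\infty^2\|\nu_0\|_1^4\ll V^3$.

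For $f\geq0$ let $C_f(x,y)=\sum_zf(z)f(xz)f(yz)$. Expanding the sums shows that $\langle C_f,C_g\rangle=\|f\circ g\|_3^3$. Therefore
\begin{equation}\label{eq:triple}
\|C_\nu-C_{\nu_0}\|_2^2=\|\nu\circ\nu\|_3^3-2\|\nu\circ\nu_0\|_3^3+\|\nu_0\circ\nu_0\|_3^3=o(V^3).
\end{equation}

\smallskip
\emph{Step 4: comparison of traces.} Fix $\eta\in(0,1]$, and define $W$ by
$$
\wh W=|\wh{1_B}|^2\,1_{|\wh{1_B}|\leq\eta N}.
$$
Then $W$ is real and $W(1/x)=W(x)$. Both $\|W\|_2^2$ and $\|r_B-W\|_2^2$ are at most $E_2(B)\ll N^3/K$. By \eqref{eq:large} we have $\|r_B-W\|_\infty\ll\eta^{-2}N/K$. Since $\|r_B\|_3\ll V$, it follows that $\|W\|_3\ll_\eta V$.

The matrix $(W(x/y))_{x,y}$ is positive semidefinite, with norm at most $\eta^2N^2$. Hence, for $f\geq0$, the matrix
$$
\CT_f=\big(f(x)^{1/2}W(x/y)f(y)^{1/2}\big)_{x,y\in\F_p^\times}
$$
is also positive semidefinite. Test $\CT_\nu$ on the vector equal to $\nu^{-1/2}$ on $B$ and to $0$ elsewhere. This vector has squared norm at most $N$, and the quadratic form takes the value $\sum_{x,y\in B}W(x/y)=\CE_\eta(B)$. So
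\begin{equation}\label{eq:eigen}
(\CE_\eta(B)/N)^3\leq\|\CT_\nu\|^3\leq\tr\CT_\nu^3.
\end{equation}
We have $\tr\CT_f^3=\sum_{x,y}C_f(x,y)W(x)W(y)W(x/y)$. By Young's inequality,
$$
\sum_{x,y}W(x)^2W(y)^2W(x/y)^2\leq\|W^2\|_{3/2}^3=\|W\|_3^6\ll_\eta V^6.
$$
Together with \eqref{eq:triple} and Cauchy--Schwarz, this gives
$$
\tr\CT_\nu^3-\tr\CT_{\nu_0}^3=o(V^{9/2})=o(N^6/K^3).
$$
Finally,
$$
\tr\CT_{\nu_0}^3\leq\|\CT_{\nu_0}\|\tr\CT_{\nu_0}^2\leq\eta^2N^2\|\nu_0\|_\infty\cdot\|\nu_0\|_\infty\|\nu_0\|_1\|W\|_2^2\ll\eta^2N^6/K^3.
$$
By \eqref{eq:eigen} we conclude that $\CE_\eta(B)\ll(\eta^{2/3}+o(1))N^3/K$, as required.
\end{proof}

\section{A majorant of optimal mass}\label{sec:sharp}

In this section we prove Proposition \ref{prop:sharp}. Fix $\eps\in(0,1/2)$ and put
$$
m=m_n(|S|+\eps KN),\qquad Z=\lceil m+\eps KN\rceil,
$$
so that $\eps KN\leq Z\leq6KN$. We need the almost-all Balog--Szemer\'edi--Gowers theorem \cite[Theorem 1.1]{ShaoBSG}, in the following form.

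\begin{theorem}[Shao]\label{thm:BSG}
For $L\geq1$ and $\kappa\in(0,1/2)$ there is $\delta>0$ with the following property. Let $X,Y,S$ be subsets of an abelian group with $|X|=|Y|=Z$ and $|S|\leq LZ$. Suppose that $x+y\in S$ for at least $(1-\delta)Z^2$ pairs $(x,y)\in X\times Y$. Then there are $X'\subset X$ and $Y'\subset Y$, each of size at least $(1-\kappa)Z$, with $|X'+Y'|\leq|S|+\kappa Z$.
\end{theorem}

\begin{lemma}\label{lem:kneser}
There is $\delta\in(0,1/2)$, depending only on $\eps$, such that whenever $X,Y\subset G$ both have size at least $Z$, fewer than $(1-\delta)|X||Y|$ pairs $(x,y)\in X\times Y$ satisfy $x+y\in S$.
\end{lemma}

\begin{proof}
Take $\delta$ from Theorem \ref{thm:BSG} with $L=3/\eps$ and $\kappa=\eps/7$. Suppose that $X,Y$ violate the conclusion. By averaging over subsets we may assume that $|X|=|Y|=Z$. We then obtain $X',Y'$, both of size greater than $m$, with $|X'+Y'|\leq|S|+\eps KN$. By Kneser's theorem \cite[Theorem 5.5]{TaoVu}, some subgroup $H$ satisfies
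$$
|X'+Y'|\geq|X'+H|+|Y'+H|-|H|.
$$
Write $d=|H|$ and $jd=\min(|X'+H|,|Y'+H|)$. Then $m<jd\leq n$ and $(2j-1)d\leq|S|+\eps KN$, contrary to the definition of $m$.
\end{proof}

We pass from a level set to a majorant by polynomial approximation, as in the transference argument of Green and Tao \cite{GreenTao}.

\begin{lemma}\label{lem:cutoff}
Let $0<a<b$ and $\kappa,L>0$. If $v:G\to\R$ satisfies $\|\wh v\|_1\leq L$, then there is $F\geq1_{\{v\geq b\}}$ with
$$
\|F\|_1\leq|\{v>a\}|+\kappa\|v\|_2^2\qquad\text{and}\qquad\|\wh F\|_1=O_{a,b,\kappa,L}(1).
$$
\end{lemma}

\begin{proof}
Choose a continuous $\phi$ with $1_{[b,\infty)}\leq\phi\leq1_{(a,\infty)}$. The function $\phi(t)/t^2$ extends continuously to $t=0$. By the Weierstrass theorem there is a polynomial $P$ with $\phi(t)\leq t^2P(t)\leq\phi(t)+\kappa t^2$ on $[-L,L]$. Take $F=v^2P(v)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
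It suffices to find constants $0<a<b$ and a real function $v$ such that
\begin{equation}\label{eq:goal}
\begin{gathered}
\|\wh v\|_1\ll1,\qquad\|v\|_2^2\leq|S|,\\
|\{v>a\}|\leq m+2\eps KN,\qquad|B\cap\{v<b\}|\leq\eps N.
\end{gathered}
\end{equation}
Indeed, Lemma \ref{lem:cutoff} with $\kappa=\eps/3$ then supplies $F$. Let $\delta$ be as in Lemma \ref{lem:kneser}, and put
$$
\theta=\eps\delta/6,\qquad u=|B|^{-1}1_S\circ1_B,\qquad X=\{u\geq1-3\theta\}.
$$

Suppose first that $|X|\geq Z$. Take $v=|X|^{-1}1_S\circ1_X$, $a=1-\delta$ and $b=1-\delta/2$. Then $0\leq v\leq1$, $\|v\|_2^2\leq|S|$ and $\|\wh v\|_1^2\leq|S|/|X|\leq3/\eps$. Lemma \ref{lem:kneser} shows that $Y=\{v>a\}$ has fewer than $Z$ elements. Moreover
$$
\sum_{y\in B}(1-v(y))=\frac{|B|}{|X|}\sum_{x\in X}(1-u(x))\leq3\theta N,
$$
so $v<b$ at no more than $6\theta N/\delta=\eps N$ points of $B$. Thus \eqref{eq:goal} holds.

Now suppose that $|X|<Z$. Write $u=v+v'$, where $\wh v$ is the restriction of $\wh u$ to the characters with $|\wh{1_B}|>\eta N$. Both parts are real, $\|v\|_2^2\leq\|u\|_2^2\leq|S|$, and $\|v'\|_2^2\leq4\eta^2|S|$. By \eqref{eq:large} and Cauchy--Schwarz, $\|\wh v\|_1\ll1/\eta$. With $h=1_B\operatorname{sgn}v'$, H\"older's inequality and regularity give
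$$
\sum_{x\in B}|v'(x)|=\langle v',h\rangle\leq|B|^{-1}|S|^{1/2}\CE_\eta(B)^{1/4}E_2(B)^{1/4}\ll\eta^{1/6}N.
$$
Fix $\eta$ so small that this sum is at most $\theta\eps N$ and $\|v'\|_2^2\leq\theta^2\eps KN$. Then $|v'|>\theta$ at no more than $\eps N$ points of $B$, and at no more than $\eps KN$ points of $G$. Since $u=1$ on $B$, and $u<1-3\theta$ outside $X$, we obtain \eqref{eq:goal} with $a=1-2\theta$ and $b=1-\theta$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:deduction}

Let $B$ be the set given by Proposition \ref{prop:regular}. Apply Proposition \ref{prop:sharp} in $\F_q$ and in $\F_q^\times$, obtaining functions $F$ and $H$ respectively. Then $FH\geq0$ everywhere, and $FH\geq1$ at no fewer than $(1-3\eps)N$ points. Put
$$
m^+=m_q(T+\eps KN),\qquad m^\times=m_{q-1}(T+\eps KN).
$$
Both are at most $4KN$. Since $m_n$ is nondecreasing, Lemma \ref{lem:gauss} gives
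$$
(1-3\eps)N\leq\frac{(m^++3\eps KN)(m^\times+3\eps KN)}{q}+O(q^{1/2})\leq\frac{m^+m^\times}{q}+33\eps N+o(N).
$$
Hence $m^+m^\times\geq(1-40\eps)qN$ for large $q$. Replacing $\eps$ by $\eps/40$ completes the proof. \qed

\begin{thebibliography}{99}

\bibitem{BKT} J. Bourgain, N. Katz and T. Tao, \emph{A sum-product estimate in finite fields, and applications}, Geom. Funct. Anal. 14 (2004), 27--57.

\bibitem{ER} G. Elekes and I. Z. Ruzsa, \emph{Few sums, many products}, Studia Sci. Math. Hungar. 40 (2003), 301--308.

\bibitem{EKP} S. Eliahou, M. Kervaire and A. Plagne, \emph{Optimally small sumsets in finite abelian groups}, J. Number Theory 101 (2003), 338--348.

\bibitem{Garaev} M. Z. Garaev, \emph{The sum-product estimate for large subsets of prime fields}, Proc. Amer. Math. Soc. 136 (2008), 2735--2739.

\bibitem{GreenTao} B. Green and T. Tao, \emph{The primes contain arbitrarily long arithmetic progressions}, Ann. of Math. 167 (2008), 481--547.

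\bibitem{Lewko} M. Lewko, \emph{A Szemer\'edi--Trotter theorem in arbitrary fields}, arXiv:2609.27023.

\bibitem{Li} L. Li, \emph{On a theorem of Schoen and Shkredov on sumsets of convex sets}, arXiv:1108.4382.

\bibitem{MX} C. Miao and R. Xie, \emph{The Szemer\'edi--Trotter estimate in finite field with its applications}, arXiv:2609.35190.

\bibitem{SS} T. Schoen and I. D. Shkredov, \emph{On sumsets of convex sets}, Combin. Probab. Comput. 20 (2011), 793--798.

\bibitem{Semchankau} A. Semchankau, \emph{A new bound for $A(A+A)$ for large sets}, J. Number Theory (2025).

\bibitem{ShaoBSG} X. Shao, \emph{On an almost all version of the Balog--Szemer\'edi--Gowers theorem}, Discrete Anal. 2019, Paper No. 12.

\bibitem{Shao} X. Shao, \emph{The sum-product phenomenon for dense subsets of finite fields}, arXiv:2604.17117.

\bibitem{Shkredov} I. D. Shkredov, \emph{Some new results on higher energies}, arXiv:1212.6414.

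\bibitem{ShSh} I. D. Shkredov and I. E. Shparlinski, \emph{Double character sums with intervals and arbitrary sets in finite fields}, arXiv:1803.08699.

\bibitem{SoeSouza} A. O. Soe and V. Souza, \emph{Asymptotic independence of solution-free constraints over finite fields}, arXiv:2611.40490.

\bibitem{TaoVu} T. Tao and V. Vu, \emph{Additive Combinatorics}, Cambridge University Press, 2006.

\bibitem{Vinh} L. A. Vinh, \emph{The Szemer\'edi--Trotter type theorem and the sum-product estimate in finite fields}, European J. Combin. 32 (2011), 1177--1181.

\end{thebibliography}
\end{document}
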